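\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.3cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\sym}{\mathfrak{S}}

\title{Pixton's relations and symmetric powers of the universal curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yin conjectured that the tautological relations on a symmetric power of the universal curve all come from the motive of the universal jacobian. We prove that in cohomology the corresponding statement is false, in all large genera, for the fibered product of four symmetric powers. Even the full system of Pixton's relations misses at least $\exp(cg^{5/6})$ independent relations there. The proof is a count, and it also shows that Pixton's relations are incomplete in the cohomology of $\M_{g,n}^{rt}$ when $g$ is large and $n\geq(8/3+\epsilon)g$. For curves with one tangent vector we identify the dual of the Faber--Zagier ring with a ring of invariants, and we place the Faber--Zagier relations in a complex whose Euler characteristic is given by an infinite product.
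\end{abstract}

\maketitle

\section{introduction}

Fix $g\geq 2$. We write $\C_g^n$ for the $n$th fibered power of the universal curve over $\M_g$, $\C_g^{[n]}$ for the $n$th symmetric power, and $\M_{g,n}^{rt}$ for the moduli space of curves with rational tails. We work over the complex numbers, with rational coefficients. Petersen \cite{Pet} described the tautological ring of $\M_{g,n}^{rt}$ in terms of that of $\C_g^n$, and showed that the one has Poincar\'e duality exactly when the other does. Faber's conjecture that they always do has since been disproved by Pixton \cite{Pix26}.

Two other descriptions of these rings are mentioned in \cite{Pet}. One is the conjecture of Pixton \cite{Pix12} that his extension of the Faber--Zagier relations is a complete set of relations. (The relations themselves were proved in \cite{PPZ,Jan17}.) The other is the conjecture of Yin \cite{Yin} that the relations on $\C_g^{[n]}$ come from the motive of the universal jacobian. Pixton's conjecture is now known to fail for stable curves. A cohomological counterexample on $\MM_{2,14}$ is given in \cite{CKPPPS}, and a counterexample in the Chow ring, with $g=10^{60}$ and $n=3\binom g3$, is announced in \cite{OAI}. Each of these rests on one specially constructed class. They leave room for the hope that Pixton's relations suffice for smooth curves, at least for the highly symmetric classes considered by Yin.

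In this note we show that they do not. Let $m=\lceil 3g/4\rceil$. If $g$ is large, then the tautological cohomology of
$$\C_g^{[m]}\times_{\M_g}\C_g^{[m]}\times_{\M_g}\C_g^{[m]}\times_{\M_g}\C_g^{[m]}$$
satisfies at least $\exp(cg^{5/6})$ relations which are linearly independent modulo those of Pixton (Theorem \ref{main}). The new relations do not follow from the finite dimensionality of the motive of the jacobian either (Remark \ref{motivic}). By taking more factors we find that Pixton's relations are incomplete in $H^\bullet(\M_{g,n}^{rt})$ whenever $n\geq(8/3+\epsilon)g$ and $g$ is large.

No special class is needed. We write down a spanning set for Pixton's relations on $\C_g^n$ (Proposition \ref{span}) and compare its size with the number of tautological monomials. In a wide range of degrees the monomials are far more numerous (Proposition \ref{count}). With four factors this range reaches past the virtual cohomological dimension of the mapping class group, where the classes in question have to vanish.

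Such a count ignores the syzygies among the relations. In Subsection \ref{fz} we examine these in the simplest case, that of $\M_{g,1}$ modulo the class $\psi$. The functionals which annihilate the Faber--Zagier relations turn out to be the polynomials in the coefficients of a power series $x(y)$ which are invariant under the flows $\dot x=x^kx'$. The relations appear as the first differential in a complex which computes the Lie algebra cohomology of these flows (Theorem \ref{fzthm}).

Let us be clear about what is not proved. The Faber--Zagier conjecture for $\M_g$ \cite{PP} and Yin's conjecture for a single symmetric power are not settled here. The new relations are only shown to hold in cohomology, and we make no attempt to say how large $g$ must be.

\section{Counting tautological relations}

\subsection{Formal tautological rings}\label{formal}

Let $S^\bullet(\C^n)$ be the algebra with generators $\kappa_a$ ($a\geq1$), $K_i$ and $D_{ij}=D_{ji}$, and relations
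$$D_{ij}D_{jk}=D_{ij}D_{ik},\qquad D_{ij}K_i=D_{ij}K_j,\qquad D_{ij}^2=-K_iD_{ij}.$$
It surjects onto the tautological ring of $\C_g^n$ for every $g$. It has a basis of \emph{monomials}
$$\kappa_{a_1}\cdots\kappa_{a_l}\prod_{B\in P}D_BK_B^{e_B},$$
where $P$ is a partition of $\{1,\ldots,n\}$, $D_B$ is the diagonal on which the points of the block $B$ coincide, and $K_B=K_i$ for any $i\in B$. In each degree, $S^\bullet(\C^n)$ injects into $H^\bullet(\C_h^n)$ once $h$ is large \cite{Mil,Loo}.

Let $\rho\colon\M_{g,n}^{rt}\to\C_g^n$ be the natural map, and let $E_S$, for $|S|\geq2$, be the boundary divisors. By \cite{FM,Li}, the cohomology of $\M_{g,n}^{rt}$ is a direct sum of shifted copies of the cohomology of spaces $\C_g^{n'}$ with $n'\leq n$, and the tautological ring decomposes in the same way \cite[\S2.3]{Pet}. The rules for multiplying in this decomposition, and for expressing a decorated boundary stratum in it, do not involve the genus. On replacing each summand by $S^\bullet(\C^{n'})$ we obtain a ring $S^\bullet(\M_n^{rt})$, generated by the classes $\kappa_a$, $K_i$ and $E_S$. In each degree it injects into $H^\bullet(\M_{h,n}^{rt})$ for large $h$. The strata algebra of $\MM_{g,n}$ maps onto it, the graphs without a vertex of genus $g$ being sent to zero.

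Pullbacks and pushforwards along $\rho$, the diagonals, the gluing maps and the forgetful maps are defined on these rings by the usual formulas. The genus enters only in forgetful pushforwards, through $\kappa_0=2g-2$. Hence we have the following principle:
\begin{quote}
An identity between formal classes whose two sides are polynomial in the genus $h$, and which holds in cohomology for all large $h\equiv g \pmod 2$, holds formally for $h=g$.
\end{quote}
This gives functoriality and the projection formula, for instance.

We recall what we need about Pixton's relations. For $\ba\in\{0,1\}^n$ and $r\geq0$, let $\Omega^r(\ba)\in S^r(\M_n^{rt})$ be the image of the class denoted $\mathcal R^r_{g,\ba}$ in \cite{PPZ}. Put $|\ba|=\sum a_i$ and call
$$\varepsilon=3r-g+1-|\ba|$$
the \emph{excess}. The defining formula shows that $\Omega^r(\ba)$ depends only on the parity of $g$, and that it is zero if the excess is odd. \emph{Pixton's relations} are obtained from the classes $\mathcal R^r_{g',\ba}$ of positive excess, in all genera $g'$, by multiplying with tautological classes and pushing forward along gluing and forgetful maps. The genera $0<g'<g$ contribute nothing to $S^\bullet(\M_n^{rt})$, since their relations are supported away from $\M_{g,n}^{rt}$. Genus zero contributes nothing since its relations are true on $\MM_{0,k}$. So only the classes $\Omega^r(\ba)$ matter.

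\begin{prop}\label{cohft}
Let $\pi$ be the map which forgets the last point.
\begin{enumerate}[\quad\upshape(1)]
\item $\Omega^r(\ba,0)=\pi^\ast\Omega^r(\ba)$.
\item If $\Omega^r(\ba,1)$ has excess $\varepsilon$, then $\pi_\ast\Omega^r(\ba,1)$ is a multiple of $(\varepsilon-2)\,\Omega^{r-1}(\ba)$.
\item The restriction of $\Omega^r(\ba)$ to $E_S\cong\M^{rt}_{g,n-|S|+1}\times\MM_{0,|S|+1}$ is a sum of classes $\Omega^{r'}(\ba')\otimes\omega$, where the excess of $\Omega^{r'}(\ba')$ is at least that of $\Omega^r(\ba)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ be Witten's $3$-spin class shifted by $3\phi\, e_1$. By \cite{PPZ}, it is a cohomological field theory with basis $e_0,e_1$, unit $e_0$ and antidiagonal metric. In genus $h$ its value on $e_{a_1}\otimes\cdots\otimes e_{a_n}$ is
$$2^h\sum_r 1728^{-r}\phi^{-(3r-h+1-|\ba|)/2}\,\mathcal R^r_{h,\ba},$$
and the terms of positive excess vanish in cohomology. The unit axiom gives (1). By the definition of the shift, inserting $e_1$ and forgetting the new point is the same as applying $\frac13\partial/\partial\phi$. This gives (2), since $\Omega^{r-1}(\ba)$ has excess $\varepsilon-2$.

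The splitting axiom expresses the restriction to $E_S$ in terms of the classes
$$\Omega^{r'}(\ba_{S^c},c)\otimes\mathcal R^{r-r'}_{0,(\ba_S,1-c)},\qquad c\in\{0,1\}.$$
The second factor is zero in cohomology unless $3(r-r')\leq|\ba_S|-c$, and this inequality is the assertion in (3). In all three cases we pass from cohomology to formal classes by the principle above.
\end{proof}

\subsection{A spanning set for Pixton's relations}

Put $\F^r_k=\rho_\ast\Omega^r(1,\ldots,1)\in S^r(\C^k)$. This class is symmetric in the $k$ points. Suppose given
\begin{itemize}
\item a partition $P$ of $\{1,\ldots,n\}$ and a finite set $Q$,
\item an exponent $e_B\geq0$ for each $B\in P\sqcup Q$,
\item a subset $T\subseteq P\sqcup Q$, whose elements we call \emph{flagged},
\item an integer $r$ with $3r\geq g+|T|$.
\end{itemize}
Let $p\colon\C^{P\sqcup Q}\to\C^T$ and $q\colon\C^{P\sqcup Q}\to\C^P$ be the projections, and let $\Delta\colon\C^P\to\C^n$ be the diagonal embedding. We call
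$$\Delta_\ast q_\ast\Big(p^\ast\F^r_{|T|}\cdot\prod_{B\in P\sqcup Q}K_B^{e_B}\Big)$$
a \emph{standard relation}. Its degree is $n+r+\sum_B(e_B-1)$. We call it \emph{reduced} if $e_B\geq1$ for the flagged elements of $Q$, and $e_B\geq2$ for the other elements of $Q$.

Let $\J_n\subseteq S^\bullet(\C^n)$ be the span of the standard relations. The spaces $\J_n$ are preserved by pushforward along diagonals. They are also preserved by pushforward along projections: forgetting a point either makes its block smaller or moves a block of size one from $P$ to $Q$.

\begin{prop}\label{span}
The map $\rho_\ast$ sends Pixton's relations into $\J_n$, and $\J_n$ is spanned by the reduced standard relations.
\end{prop}

\begin{proof}
Let $\I_n$ be the set of $\xi\in S^\bullet(\M_n^{rt})$ such that $\rho_\ast(\gamma\xi)\in\J_n$ for all $\gamma\in S^\bullet(\M_n^{rt})$. This is an ideal. Under $\rho$, forgetting a point corresponds to a projection, and attaching a rational tail corresponds to a diagonal. So the projection formula shows that the ideals $\I_n$ are preserved by forgetful and gluing pushforwards. For the first claim it is thus enough to show that $\Omega^r(\ba)\in\I_n$ when the excess is positive.

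We use induction on $n$. Any $\gamma$ is a linear combination of monomials in the $\kappa_a$ and $K_i$ and of multiples of the divisors $E_S$. By Proposition \ref{cohft}(3) and the induction hypothesis, $E_S\cdot\Omega^r(\ba)$ lies in $\I_n$. If $\gamma$ is a monomial in the $\kappa_a$ and $K_i$, let $T=\{i:a_i=1\}$. The map $\M_{g,n}^{rt}\to\M_{g,T}^{rt}\times_{\M_g}\C_g^{n-|T|}$ is birational, so Proposition \ref{cohft}(1) gives
$$\rho_\ast(\gamma\cdot\Omega^r(\ba))=\gamma\cdot p^\ast\F^r_{|T|}.$$
This is a standard relation, in which each factor $\kappa_a$ comes from an unflagged element of $Q$ with exponent $a+1$.

For the second claim, an unflagged element of $Q$ with exponent $0$ or $1$ contributes the scalar factor $0$ or $2g-2$. A flagged element with exponent $0$ can be removed by Proposition \ref{cohft}(2). Indeed, we may assume that the excess $\varepsilon$ is even. If $\varepsilon=2$ the relation is zero, and otherwise the new excess $\varepsilon-2$ is still positive.
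\end{proof}

\subsection{Products of symmetric powers}

Fix $N\geq1$. Let $n=Nm$, and divide the points into $N$ colours with $m$ points each. The group $G=(\sym_m)^N$ acts on $\C_g^n$, with quotient the fibered product of $N$ copies of $\C_g^{[m]}$. The \emph{content} of a set of points is the vector $v\in\N^N$ which counts its elements of each colour. We write $|v|$ for the sum of the entries of a vector.

Call a monomial \emph{light} if it has a block of size one with exponent $0$ or $1$. Let $\overline S{}^\bullet(\C^n)$ be the quotient of the vector space $S^\bullet(\C^n)$ by the span of the light monomials. For an integer $b$, put
$$U=\overline S{}^{n+b}(\C^n)^G,$$
and let $U'\subseteq U$ be the image of the part of $\J_n^G$ of degree $n+b$. We want to show that $U'$ is much smaller than $U$.

We need a lower bound for the number of partitions of a vector. The asymptotics are classical. We include a proof, which uses the probabilistic device of Fristedt \cite{Fri}.

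\begin{prop}\label{vector}
Let $j\geq2$, and let $v=v(g)\in\N^j$ satisfy $v_i/g\to\nu_i>0$ as $g\to\infty$. Put $E=(\zeta(j+1)\,\nu_1\cdots\nu_j\,g^j)^{1/(j+1)}$. There are at least $\exp((j+1+o(1))E)$ multisets of vectors $u\in\N^j$ with $|u|\geq2$ whose sum is $v$.
\end{prop}

\begin{proof}
Let $x_i=E/(\nu_ig)$, so that $x\to0$ along a ray. Choose the multiplicities of the vectors $u$ independently, with geometric distributions of ratio $e^{-x\cdot u}$. A multiset with sum $v'$ then has probability $e^{-x\cdot v'}/Z$, where
\begin{equation}\label{riemann}
\log Z=-\sum_u\log(1-e^{-x\cdot u})\sim\frac{-1}{x_1\cdots x_j}\int_{\mathbf R_{\geq0}^j}\log(1-e^{-|s|})\,ds=\frac{\zeta(j+1)}{x_1\cdots x_j}.
\end{equation}
The right hand side equals $E$. The same comparison with an integral shows that $v_i'$ has mean $(1+o(1))E/x_i\sim\nu_ig$ and variance $O(E/x_i^2)=o(g^2)$. By Chebyshev's inequality, with probability at least $1/2$ we have $v_i'=(1+o(1))\nu_ig$ for all $i$. Each multiset with such a sum has probability $\exp(-(j+1+o(1))E)$, and the number of such sums is polynomial in $g$. So one of these sums is attained by at least $\exp((j+1+o(1))E)$ multisets.

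Apply this with $(1-\delta)\nu$ in place of $\nu$, add the single part $v-v'$ to each multiset, and let $\delta\to0$.
\end{proof}

\begin{prop}\label{count}
Let $g\to\infty$ with $b/g\to\beta>0$ and $m/g\to\mu>0$. Suppose that one of the following holds:
\begin{enumerate}[\quad\upshape(i)]
\item $2\mu<3\beta-1<1$;
\item the number $\omega=(3\beta-1+2N\mu)/(N+1)$ is positive, and $\frac23\omega^{N+1}<\beta(2\mu)^N$.
\end{enumerate}
Put $X=g^{(N+1)/(N+2)}$. Then there is $c>0$ such that for all large $g$,
$$\dim U\geq e^{cX}\qquad\text{and}\qquad\dim U'\leq e^{-cX}\dim U.$$
\end{prop}

\begin{proof}
Write $\zeta=\zeta(N+2)$. The space $U$ has a basis indexed by the $G$-orbits of monomials which are not light. To a vector $(a,v)\in\N\times\N^N$ with $a+|v|\geq2$ we associate the factor $\kappa_a$ if $v=0$, and a block of content $v$ and exponent $a+1$ otherwise. In this way distinct multisets with sum $(b,m,\ldots,m)$ give distinct orbits of monomials of degree $n+b$, none of them light. By Proposition \ref{vector},
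\begin{equation}\label{lower}
\log\dim U\geq\Big((N+2)(\zeta\beta\mu^N)^{1/(N+2)}+o(1)\Big)X.
\end{equation}

By Proposition \ref{span}, $U'$ is spanned by orbit sums of reduced standard relations. Give each $B\in P\sqcup Q$ the \emph{type} $(a,v,f)$. Here $a=e_B-1$, the vector $v$ is the content of $B$ (zero if $B\in Q$), and $f$ is $1$ or $0$ according as $B$ is flagged or not. The multiset of types determines the orbit, because $r=b-\sum a$. The condition $3r\geq g+|T|$ becomes
\begin{equation}\label{budget}
\sum(3a+f)\leq3b-g,
\end{equation}
and we also have $\sum|v|=Nm$. If an unflagged block of size one has exponent $0$, then the relation is pulled back along a projection, and all its monomials are light. So we need only allow the following types:
\begin{enumerate}[\quad(a)]
\item $f=0$, $a\geq0$ and $(a,v)\neq0$;
\item $f=1$ and $a\geq0$;
\item $f=0$, $a=-1$ and $|v|\geq2$;
\item $f=1$, $a=-1$ and $|v|\geq1$.
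\end{enumerate}

Fix real numbers $x>2t>0$, and put $s=g^{-1/(N+2)}$, so that $sg=s^{-N-1}=X$. The number $t(3a+f)+x|v|$ is positive for every allowed type. By \eqref{budget},
$$\dim U'\leq e^{st(3b-g)+sxNm}\prod_{(a,v,f)}\big(1-e^{-st(3a+f)-sx|v|}\big)^{-1}.$$
As in \eqref{riemann}, each of the families (a) and (b) contributes $(\zeta/(3tx^N)+o(1))X$ to the logarithm of the product. The families (c) and (d) are only $N$-dimensional, and contribute $O(s^{-N})=o(X)$. Hence
\begin{equation}\label{upper}
\log\dim U'\leq\Big((3\beta-1)t+N\mu x+\frac{2\zeta}{3tx^N}+o(1)\Big)X.
\end{equation}

It remains to choose $t$ and $x$. In case (i) we take
$$t=\frac{\eta}{3\beta-1},\qquad x=\frac\eta\mu,\qquad\text{where }\eta^{N+2}=\tfrac23\zeta(3\beta-1)\mu^N.$$
In case (ii) we take
$$t=\frac\eta\omega,\qquad x\searrow2t,\qquad\text{where }\eta^{N+2}=\tfrac23\zeta\,2^{-N}\omega^{N+1}.$$
The constant in \eqref{upper} is $(N+2)\eta$ in the first case and tends to $(N+2)\eta$ in the second. In both cases the hypothesis gives $\eta^{N+2}<\zeta\beta\mu^N$. The proposition follows by comparison with \eqref{lower}.
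\end{proof}

The next proposition is the source of the new relations.

\begin{prop}\label{vanish}
If $n+2b>4g-5$, then every element of $U$ lifts to an element of $S^{n+b}(\C^n)^G$ which vanishes in $H^\bullet(\C_g^n)$.
\end{prop}

\begin{proof}
Put $z_i=K_i/(2g-2)-\kappa_1/(2(2g-2)^2)$. Let $p_i$ forget the $i$th point, and define an operator on $S^\bullet(\C^n)$ by
$$\Pi_i\xi=\xi-z_i\cdot p_i^\ast p_{i\ast}\xi-p_i^\ast p_{i\ast}(z_i\xi).$$
The last two terms are combinations of light monomials. So $\Pi_1\cdots\Pi_n\xi$ and $\xi$ have the same image in $\overline S{}^\bullet(\C^n)$.

In cohomology, $\Pi_i$ is the relative K\"unneth projector of the $i$th factor onto the local system $\mathbb V$ of first cohomology groups of the curves \cite[\S2.3]{PTY}. Thus for $\xi$ of degree $n+b$, the class of $\Pi_1\cdots\Pi_n\xi$ lies in a summand of $H^{2n+2b}(\C_g^n)$ isomorphic to $H^{n+2b}(\M_g,\mathbb V^{\otimes n})$. This group is zero, because the mapping class group has virtual cohomological dimension $4g-5$ \cite{Har}. Averaging over $G$ gives an invariant lift.
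\end{proof}

We identify a formal class $\xi$ on $\C^n$ with its pullback $\rho^\ast\xi$. In particular, it makes sense to ask whether $\xi$ is in the span of Pixton's relations.

\begin{thm}\label{main}
\begin{enumerate}[\upshape(1)]
\item There is $c>0$ such that the following holds for all large $g$. Let $m=\lceil3g/4\rceil$. On the fibered product of four copies of $\C_g^{[m]}$, in codimension $4m+\lceil g/2\rceil$, there are at least $\exp(cg^{5/6})$ tautological relations in cohomology which are linearly independent modulo Pixton's relations.
\item Let $\epsilon>0$. For all large $g$ and all $n\geq(8/3+\epsilon)g$, Pixton's relations do not span the tautological relations in $H^\bullet(\C_g^n)$, nor those in $H^\bullet(\M_{g,n}^{rt})$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $n+2b>4g-5$. Lift a basis of a complement of $U'$ in $U$ as in Proposition \ref{vanish}. The lifts are relations in cohomology. If a linear combination $\xi$ of them is in the span of Pixton's relations, then $\xi=\rho_\ast\rho^\ast\xi$ lies in $\J_n^G$ by Proposition \ref{span}. Its image in $U$ then lies in $U'$, so the combination is trivial. We have found $\dim U-\dim U'$ relations which are independent modulo Pixton's.

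For (1), take $N=4$ and $b=\lceil g/2\rceil$. Then $n+2b\geq4g$. We have $\beta=1/2$, $\mu=3/4$ and $\omega=13/10$, and
$$\tfrac23\big(\tfrac{13}{10}\big)^5<\tfrac52<\tfrac{81}{32}=\tfrac12\big(\tfrac32\big)^4.$$
So case (ii) of Proposition \ref{count} applies.

For (2), put $\nu=8/3+\epsilon/2$, and choose $\beta$ with $1/3<\beta<2/3$ and $\nu+2\beta>4$. Choose $N$ so large that $\mu=\nu/N$ satisfies $2\mu<3\beta-1$. Let $m=\lceil\mu g\rceil$ and $b=\lceil\beta g\rceil$. Case (i) of Proposition \ref{count} gives, for large $g$, a relation $\xi$ on $n_0=Nm\leq(8/3+\epsilon)g$ points which is not in the span of Pixton's. Its pullback to more points is not in that span either, since $\pi_\ast(K_{n+1}\cdot\pi^\ast\xi)=(2g-2)\xi$.
\end{proof}

\begin{rem}\label{motivic}
The relations in \cite{Yin} are derived from the fact that the motive of the universal jacobian has no components of degree above $2g$. On powers of the curve, this finite dimensionality is expressed by the relation $\theta^{g+1}=0$, pulled back along Abel--Jacobi maps. Clader and Janda \cite{CJ} proved that these pullbacks follow from Pixton's relations. Therefore the relations of Theorem \ref{main} cannot be obtained from them by tautological correspondences. Note also that the relations in part (1) only involve representations of $\sym_n$ with at most four rows, however large the genus is.
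\end{rem}

\begin{rem}
For Chow rings we obtain an alternative. For each of the spaces in Theorem \ref{main}, either Pixton's relations are incomplete in the Chow ring, or the cycle class map is not injective on the tautological ring.
\end{rem}

\begin{rem}
For $N=1$, condition (ii) describes the ellipse $(3\beta-1)^2+(2\mu-1)^2<1$. Inside it, Pixton's conjecture predicts that $U$ has asymptotically the same dimension as the corresponding tautological group of $\C_g^{[m]}$. There is no conflict with Proposition \ref{vanish}, since $\mu+2\beta<2$ on this ellipse.
\end{rem}

\subsection{The Faber--Zagier relations and their syzygies}\label{fz}

Let $S^\bullet=\Q[\kappa_1,\kappa_2,\ldots]$. If $I$ is a power series in one variable with invertible constant term, let $c_1,c_2,\ldots$ be the coefficients of $\log(I/I(0))$, and let $\{I\}_d$ be the part of degree $d$ of $\exp(-\sum c_a\kappa_a)$. Put
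$$A=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}z^i,\qquad B=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\frac{6i+1}{6i-1}z^i,$$
$$\Psi=(1+p_3z+p_6z^2+\cdots)A+(p_1+p_4z+p_7z^2+\cdots)B,$$
and expand $\{\Psi\}_d=\sum_\sigma R_{d,\sigma}\,p^\sigma$. Here $\sigma$ runs over the partitions with no part congruent to $2$ modulo $3$. Define
$$F_g^d=S^d/\operatorname{span}\{R_{d,\sigma}:|\sigma|<3d-g\}.$$
These are the Faber--Zagier relations \cite{PP} without their parity condition. They are what remains of Pixton's relations \cite{Pix12} on $\M_{g,1}$ after setting $\psi=0$, the two parities coming from the two insertions at the marked point. We have dropped the factor $(1-p_1)^{-\kappa_0}$, which does not affect the span.

Let $x=\sum_{k\geq2}x_ky^k$ and $\Lambda=\Q[x_2,x_3,\ldots]$, where $x_k$ has \emph{degree} $1$ and \emph{weight} $k$. For $k\geq1$ define a derivation of $\Lambda$ by $\delta_kx=x^kx'$. It raises the degree by $k$ and the weight by $1$. Since $\delta_k\delta_lx=(x^{k+l}x')'$, the $\delta_k$ span an abelian Lie algebra $\uu$. Finally, let
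$$I_x(\hbar)=\frac{\int e^{-x/\hbar}\,dy}{\int e^{-x_2y^2/\hbar}\,dy}=1+\frac{15x_3^2-12x_2x_4}{16x_2^3}\,\hbar+\cdots$$
be the formal Laplace expansion at $y=0$. The coefficient of $\hbar^a$ has degree $-a$ and weight $0$.

\begin{prop}\label{pole}
Let $\varphi$ be a linear functional on $S^d$. Then $x_2^g\,\varphi\{I_x\}_d\in\Lambda[x_2^{-1}]$ lies in $\Lambda$ if and only if $\varphi$ factors through $F_g^d$.
\end{prop}

\begin{proof}
We use the cubic normal form of \cite{CFU}. Substitute
$$x=su^2+u^3,\qquad dy=(w_0+w_1u+w_2u^2+\cdots)\,du,$$
where $y=0$ at $u=0$. This defines a homomorphism $\Lambda\to\Q[w_0^{\pm1},w_1,\ldots][s]$ with $x_2\mapsto sw_0^{-2}$. The induced map modulo $x_2$ and $s$ is injective, because every complex power series of order three is the cube of a coordinate. So the order of vanishing along $x_2=0$ is the same as the order in $s$.

Write $\langle h\rangle=\int h\,e^{-(su^2+u^3)/\hbar}du\,/\int e^{-su^2/\hbar}du$ and $z=\hbar/(64s^3)$. Expanding $e^{-u^3/\hbar}$ and taking Gaussian moments gives
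$$\langle1\rangle=A(z),\qquad\langle s+3u\rangle=-sB(z).$$
Integration by parts gives
$$3\langle u^{j+2}\rangle+2s\langle u^{j+1}\rangle=64j\,s^3z\langle u^{j-1}\rangle.$$
Put $H_{3i}=z^iA$ and $H_{3i+1}=z^iB$. By induction, $s^{-j}\langle u^j\rangle$ is a rational linear combination of the $H_i$ with $i\leq j$, and $H_j$ occurs in it whenever $j\not\equiv2\pmod3$.

Now $I_x=w_0^{-1}\sum_jw_j\langle u^j\rangle$. After completing at $s$, it follows that $I_x$ is a unit times $\Psi$, where the unit does not depend on $z$ and where $p_i=s^iq_i$, with $q_i$ congruent modulo $s$ to a nonzero multiple of $w_i/w_0$. Thus
$$\varphi\{I_x\}_d=(64s^3)^{-d}\sum_\sigma\varphi(R_{d,\sigma})\,s^{|\sigma|}q^\sigma.$$
The $q^\sigma$ are linearly independent modulo $s$. So the order is at least $-g$ exactly when $\varphi(R_{d,\sigma})=0$ for all $|\sigma|<3d-g$.
\end{proof}

\begin{thm}\label{fzthm}
Fix $g\geq2$ and $d\geq0$, and consider the part of $H^\bullet(\uu,\Lambda)$ of degree $g-d$ and weight $2g$.
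\begin{enumerate}[\quad\upshape(1)]
\item The map $\varphi\mapsto x_2^g\,\varphi\{I_x\}_d$ is an isomorphism from $(F_g^d)^\vee$ onto this part of $H^0(\uu,\Lambda)$.
\item This part of $H^\bullet(\uu,\Lambda)$ is the cohomology of a finite complex $C^0\to C^1\to\cdots$, in which $\dim C^{r-2}$ is the coefficient of $t^{2g-r(g-d)}$ in
$$t^{\binom{r-1}2}\prod_{i=1}^{r-2}\frac1{1-t^i}\prod_{\substack{j\geq1\\ j\not\equiv-1\bmod r}}\frac1{1-t^j}.$$
\item The linear map $C^0\to C^1$ is isomorphic to $\varphi\mapsto(\varphi(R_{d,\sigma}))_{|\sigma|<3d-g}$. Hence the space of syzygies among the relations defining $F_g^d$ has dimension
$$\dim H^1(C^\bullet)+\operatorname{rank}(C^1\to C^2).$$
\end{enumerate}
\end{thm}

\begin{proof}
For $r\geq2$, let $M_r$ be the quotient of $\Lambda[x_2^{-1},\ldots,x_r^{-1}]$ by the sum of the submodules in which one of $x_2,\ldots,x_{r-1}$ is not inverted. It has a basis of monomials in which $x_2,\ldots,x_{r-1}$ have negative exponents, $x_r$ has any exponent, and the remaining exponents are nonnegative. From these bases one sees that the Cousin complex
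$$0\to\Lambda\to M_2\to M_3\to\cdots$$
is an exact sequence of $\uu$-modules.

The cochain complex of $M_r$ is obtained by adjoining odd variables $\xi_k$, of degree $-k$ and weight $-1$, with differential $\sum\xi_k\delta_k$. Consider the grading given by weight minus $r$ times degree. It is $0$ on $x_r$, it is $r-i$ on $x_i^{-1}$ for $i<r$, it is $i-r$ on $x_i$ for $i>r$, and it is $kr-1$ on $\xi_k$. So the cochain complex is finite dimensional in each degree and weight.

Filter it by the exponent of $x_r$ minus the sum of the indices of the $\xi_k$ which occur. Every term of $\xi_k\delta_k$ has the form $\xi_kx_{i_0}\cdots x_{i_k}\,\partial/\partial x_j$. Such a term raises the filtration by at most one, with equality only if $i_0=\cdots=i_k=r$. The leading part of the differential is therefore
$$\sum_{k\geq1}r\,x_r^{k+1}\,\xi_k\,\frac{\partial}{\partial x_{kr+r-1}}.$$
Since $x_r$ is invertible, this is the de Rham differential in the variables $x_{kr+r-1}$. It follows that $H^i(\uu,M_r)=0$ for $i>0$, and that $M_r^\uu$ has the same Hilbert series as the span of the basis monomials which do not involve these variables. Let $C^{r-2}$ be the part of $M_r^\uu$ of degree $g-d$ and weight $2g$. Counting these monomials by the grading above gives the formula in (2), which vanishes for large $r$. This proves (2).

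We have $\delta_kI_x=0$, because $\delta_kx_2=0$ and $x^ke^{-x/\hbar}dx$ is the derivative of a polynomial in $x$ and $\hbar$ times $e^{-x/\hbar}$. The coefficient of $\hbar^a$ in $I_x$ is a nonzero multiple of $x_{2a+2}/x_2^{a+1}$ plus terms in earlier variables, so these coefficients are algebraically independent. Hence $\varphi\mapsto x_2^g\,\varphi\{I_x\}_d$ embeds $(S^d)^\vee$ in $C^0$. By (2) with $r=2$, the two spaces have the same dimension. Now (1) follows from Proposition \ref{pole}.

Finally, (2) with $r=3$ says that $\dim C^1$ is the number of $\sigma$ with $|\sigma|<3d-g$. The two maps in (3) thus have the same source, the same kernel, and targets of the same dimension.
\end{proof}

\begin{rem}
That the Faber--Zagier relations are polar parts at an $A_2$ singularity is the point of view of \cite{PPZ} and of Janda \cite{Jan18}. The term $C^{r-2}$ is the contribution of the singularity $A_{r-1}$, that is, of $x=y^r$.
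\end{rem}

\begin{rem}
Computing with the cochain complex of $\Lambda$, we see that the Euler characteristic of $C^\bullet$ is the coefficient of $u^{2g}z^{g-d}$ in
$$\prod_{k\geq1}(1-u^{-1}z^{-k})\Big/\prod_{k\geq2}(1-u^kz).$$
For $g=2,3,4$ and $d=0,\ldots,g$, these coefficients are
$$(1,0,-1),\qquad(1,1,-1,-1),\qquad(1,1,0,-3,0).$$
They agree with the coefficients of $q^{3g-1-d}$ in $(q-1)\cdot\#\M_{g,1}(\mathbf F_q)$, which is known in these genera \cite{Ber,BFP}. This suggests that $H^\bullet(\uu,\Lambda)$ describes a range of the homology of the moduli space of curves with a nonzero tangent vector, including its odd part. We have no proof of this.
\end{rem}

\end{document}
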